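\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{que}[equation]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{graph}

\title[A Converse to the Nonabelian Stokes Theorem]
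{A Converse to the Nonabelian Stokes Theorem, and the Universality of
Hofer's Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonabelian Stokes Theorem bounds the holonomy of a connection around a
loop by the size of the curvature times the area of any spanning disc. We
prove a {\em converse}. On a closed Riemannian manifold, or in euclidean
space, the least area of a spanning disc equals the supremum of the Hofer
norm of the holonomy, over all {\em Hamiltonian connections} with curvature
at most $1$. This is a duality theorem for the Plateau problem for discs,
parallel to Federer's duality for real chains. The analogous statement for
unitary connections is false, even in the plane and even up to a constant
factor.

The main ingredient is a {\em universality theorem for Hofer's metric}: every
group with a bi-invariant metric can be approximated, with arbitrarily small
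error, by the Hamiltonian groups of $\R^{2N}$.

The proofs combine a cascade of cutoffs in a product of cotangent bundles, an
inequality of Milnor--Wood type, and averaging over cubical grids.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{}
In this paper we show that {\em nonabelian multiplicative integration
computes the least area of a spanning disc}.

We start with the abelian picture. Let $X$ be a Riemannian manifold and
$\sigma$ a piecewise smooth loop in $X$. The {\em filling area}
$\Fill(\sigma)$ is the infimum of the areas of piecewise smooth maps from the
disc to $X$ with boundary $\sigma$. It is $\infty$ when $\sigma$ is not
contractible. This is the quantity minimized in the classical Plateau problem,
and it is the quantity whose growth defines the Dehn function.

If $\alpha$ is a real $1$-form and $|\d\alpha|\leq 1$ on unit simple
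bivectors, then $\int_\sigma\alpha\leq\Fill(\sigma)$ by the Stokes Theorem.
This is the method of {\em calibrations} \cite{HL}. By Federer's duality
theorem \cite{Fe}, the supremum of these integrals is the least mass of a real
$2$-chain bounded by $\sigma$. That can be far smaller than $\Fill(\sigma)$,
since real chains may have handles, fractional multiplicities and cancelling
sheets. For instance, the commutator of two loops around disjoint regions of
the plane has positive filling area, but every $1$-form integrates to zero on
it.

\subsection{}
Now let $G$ be a Lie group whose Lie algebra $\g$ has a norm invariant under
the adjoint action. For $g\in G$ let $\norm{g}$ be the infimum of the lengths
of paths from $1$ to $g$. A connection $\alpha\in\Omega^1(X,\g)$ has a
multiplicative integral, or holonomy, $\MI(\alpha\mid\sigma)\in G$, and a
curvature
\[ \curv(\alpha):=\d\alpha+\tfrac12[\alpha,\alpha]. \]
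We write $\norm{\curv(\alpha)}_\infty$ for the supremum of the norm of the
curvature on unit simple bivectors.

The $2$-dimensional nonabelian Stokes Theorem, in the forms given by
Schlesinger and by Yekutieli \cite{Ye}, presents $\MI(\alpha\mid\sigma)$ as a
limit of products, over a spanning disc, of conjugates of exponentials of the
curvature. Consequently
\begin{equation}\label{eqn:stokes}
\norm{\MI(\alpha\mid\sigma)}\leq\norm{\curv(\alpha)}_\infty\cdot\Fill(\sigma).
\end{equation}
The surface has to be a disc here. So one may ask whether nonabelian
connections detect all the area that ordinary forms miss.

\subsection{}
They do, provided $G$ is allowed to be a group of Hamiltonian
diffeomorphisms. For a symplectic manifold $W$ let $\Ham(W)$ be the group
generated by the flows of compactly supported Hamiltonians $H$. Its Lie
algebra has the invariant norm $\osc(H)=\max H-\min H$, and the resulting norm
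on $\Ham(W)$ is {\em Hofer's norm} \cite{Ho}. By a {\em Hamiltonian
connection} on $X$ we mean a smooth $1$-form with values in the Lie algebra of
$\Ham(W)$, where $W=\R^{2N}/\lambda\Z^{2N}$ is a standard symplectic torus.
Here is our main result.

\begin{thm}[Converse Stokes Theorem]\label{thm:A}
Let $X$ be a closed connected Riemannian manifold, or a Riemannian covering
of one, such as euclidean space. Given positive numbers $L,E,\epsilon$, there
is a Hamiltonian connection $\alpha$ on $X$ with
$\norm{\curv(\alpha)}_\infty\leq1$, such that
\[ \min\bigl(\Fill(\sigma),E\bigr)-\epsilon\ \leq\
\norm{\MI(\alpha\mid\sigma)}\ \leq\ \Fill(\sigma) \]
for every piecewise smooth loop $\sigma$ of length at most $L$.
\end{thm}

\begin{cor}[Duality for Discs]\label{cor:A}
For every piecewise smooth loop $\sigma$ in $X$ one has
\[ \Fill(\sigma)=\sup\,\bigl\{\,\norm{\MI(\alpha\mid\sigma)}\ :\
\alpha\text{ Hamiltonian},\ \norm{\curv(\alpha)}_\infty\leq1\,\bigr\}. \]
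In particular the supremum is finite if and only if $\sigma$ is contractible.
\end{cor}

There is no hypothesis on $\pi_1(X)$, on the dimension of $X$, or on the
self-intersections of $\sigma$. The dimension of the torus depends on the
data, and we do not assert that the supremum is attained.

\subsection{}
The choice of structure group matters. Unitary connections, of whatever rank,
obey a stronger inequality than (\ref{eqn:stokes}).

\begin{thm}[Failure for Unitary Connections]\label{thm:C}
For every $\epsilon>0$ there is a polygonal loop $\sigma$ in $\R^2$ with
$\Fill(\sigma)>0$ and the following property. For every $N$, every unitarily
invariant norm on $N\times N$ matrices, and every
$\alpha\in\Omega^1(\R^2,\mathfrak u(N))$, one has
\[ \norm{\MI(\alpha\mid\sigma)}\leq
\epsilon\cdot\norm{\curv(\alpha)}_\infty\cdot\Fill(\sigma). \]
\end{thm}

\subsection{}
Theorem \ref{thm:A} rests on a statement in Hofer geometry. A {\em normed
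group} is a group $\Gamma$ with a function $|-|:\Gamma\to[0,\infty)$
satisfying
\[ |1|=0,\qquad |g^{-1}|=|g|=|hgh^{-1}|,\qquad |gh|\leq|g|+|h|. \]
Nontrivial elements may have norm zero.

\begin{thm}[Universality of Hofer's Metric]\label{thm:B}
Let $\Gamma$ be a normed group, $T\subset\Gamma$ a finite set, and
$\epsilon>0$. For all sufficiently large $N$ there is a map
$\phi:\Gamma\to\Ham(\R^{2N})$ such that
\[ \norm{\phi(g)\phi(h)\phi(gh)^{-1}}\leq\epsilon\qquad\text{and}\qquad
\bigl|\,\norm{\phi(g)}-|g|\,\bigr|\leq\epsilon \]
for all $g,h\in T$. Hence every separable group with a bi-invariant metric is
isometrically isomorphic to a subgroup of the metric ultraproduct of the
groups $\Ham(\R^{2N})$, $N\geq1$, along any nonprincipal ultrafilter.
\end{thm}

Thus an inequality between Hofer norms of words that holds in all dimensions
is a formal consequence of bi-invariance. Taking $|g|=1$ for all $g\neq1$, we
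see that the Hamiltonian analogue of soficity holds for every group.

\subsection{}
Let us describe the proofs. The only symplectic rigidity we use is the known
formula for the Hofer distance between two exact graphs, recalled in Section
\ref{sec:prelim}. The work lies in constructing diffeomorphisms for which
prescribed words have {\em small} norm.

It is not hard to make generators of a group act on a cotangent bundle $T^*Q$
by Hamiltonians that are small near finitely many given graphs. But these
Hamiltonians are large elsewhere, and cutting them off destroys the relations.
In Section \ref{sec:cascade} we use $m$ copies of $T^*Q$, each with weight
$1/m$, and we cut off the action on each copy according to the position of
the point in the others. The cutoffs are nested in such a way that at any
point of the product at most one copy violates a relation. The error in
Hofer's norm is then of order $1/m$. We call this device the {\em cascade}.

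To get isometric approximations we need an action on $Q$ with sharp
constants. Such an action is constructed in Section \ref{sec:univ} for
generators that are involutions. Section \ref{sec:invol} reduces the general
case to this one.

\subsection{}
In Section \ref{sec:area} we embed $X$ in a euclidean space so that its area
is nearly the sum of the areas of the coordinate projections. Filling area in
$X$ is then bounded by counting squares in a fine cubical grid. In Section
\ref{sec:converse} we apply Theorem \ref{thm:B} to the group of edge loops of
the grid. This gives a connection whose curvature has the right bound in the
mean. A product of rescaled translates of it has the right bound at every
point, and this proves Theorem \ref{thm:A}. Theorem \ref{thm:C} is proved in
Section \ref{sec:unitary}.

\subsection{}
We close the introduction by comparing with earlier work. The notation $\MI$
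is that of \cite{Ye}. The $3$-dimensional Stokes Theorem proved there has an
abelian integral on one side, so it is the $2$-dimensional theorem whose
converse calls for nonabelian calibrations. For finite dimensional $G$,
inequality (\ref{eqn:stokes}) is proved by Chanillo and Van Schaftingen
\cite{CV}. Hofer norms of curvatures were studied, following Gromov's K-area,
by Polterovich \cite{Po} and Entov \cite{En}. They fix the fiber and optimize
over connections on a surface, whereas we fix a manifold and a loop and let
the fiber vary.

Free groups were embedded in asymptotic cones of Hamiltonian groups in
\cite{AGK}. The closest result to Theorem \ref{thm:B} is the recent theorem of
Polterovich and Shelukhin \cite{PS}, that the free group of rank two, with its
conjugation-invariant word norm, has a bi-Lipschitz embedding in $\Ham(S^2)$.
That theorem treats one norm in a fixed dimension. Ours treats all norms on
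all groups, without distortion, in growing dimension. Neither contains the
other, and the methods are different.

Doucha \cite{Do} found a universal ultraproduct of finite groups for {\em left
invariant} metrics. For bi-invariant metrics finite groups do not suffice
\cite{NST}. It is also now known that some abstract groups cannot be
approximated by symmetric groups, nor by unitary groups in the operator or
normalized Hilbert--Schmidt norms; see \cite[Appendix]{FSS} and the references
there.

Turning a homomorphism on one coordinate at a time recalls the construction of
Hartman and Mycielski \cite{HM}. Cutting it off along a slow homotopy recalls
Voiculescu's work on quasidiagonality \cite{Vo}. Other borrowed ideas are
credited where they are used.

\section{Hamiltonian Groups and Connections}\label{sec:prelim}

\subsection{Conventions}
Families of Hamiltonians and of Hamiltonian diffeomorphisms are smooth, and
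are supported in a common compact set. The time-one map of a vector field $V$,
or of a Hamiltonian $H$, is written $\exp(V)$ or $\exp(H)$. We identify
$\R^{2N}=T^*\R^N$.

{\em Rescaling by $c>0$} means conjugation by the dilation
$x\mapsto\sqrt c\,x$ of $\R^{2N}$. It multiplies all norms and lengths by $c$.
The dilation takes $\gr(\d U)$ to $\gr(\d U')$, where
$U'(q)=c\,U(q/\sqrt c)$.

We shall use the standard {\em variation formula}. If
$\kappa^\theta=\exp(H_1^\theta)\cdots\exp(H_n^\theta)$, then the path
$\theta\mapsto\kappa^\theta$ is generated by the Hamiltonian whose value at
$\kappa^\theta(x)$ is the integral of the functions
$\partial_\theta H_i^\theta$ along the broken trajectory from $x$ to
$\kappa^\theta(x)$.

\begin{lem}\label{lem:shorten}
Any path from $1$ to $h$ in $\Ham(\R^{2N})$ is homotopic, with fixed
endpoints, to paths of length arbitrarily close to $\norm{h}$.
\end{lem}

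\begin{proof}
Write it as the pointwise product of a nearly shortest path and a loop.
Rescaling the loop by $c$, as $c$ decreases from $1$, is a homotopy that makes
its length as small as we like.
\end{proof}

\subsection{The Stokes Inequality}
Let $G$ be a Hamiltonian group or a unitary group, with its invariant norm.
For a path $\sigma:[0,1]\to X$ we put $\MI(\alpha\mid\sigma):=g(1)$, where
$g^{-1}\d g=\sigma^*(\alpha)$ and $g(0)=1$. This is multiplicative under
concatenation of paths.

\begin{lem}\label{lem:stokes}
For a piecewise smooth disc $\tau$ one has
$\norm{\MI(\alpha\mid\partial\tau)}\leq\int\norm{\tau^*\curv(\alpha)}$.
\end{lem}

\begin{proof}
After subdividing, the holonomy is a product of conjugates of the holonomies
of the pieces. So we may assume that $\tau$ is a smooth map of the square,
with coordinates $(s,t)$. By a gauge transformation we arrange that
$\tau^*(\alpha)=a(s,t)\,\d s$ with $a(s,0)=0$. The curvature is
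$\partial_ta\,\d t\wedge\d s$. Only the top edge contributes to the holonomy,
whose norm is therefore at most
$\int\norm{a(s,1)}\,\d s\leq\iint\norm{\partial_ta}$.
\end{proof}

\subsection{Lower Bounds}
The next theorem is due to Milinkovi\'c \cite[Proposition 1]{Mi}.

\begin{thm}\label{thm:graphs}
Let $B$ be a closed connected manifold and $U,U'\in C^\infty(B)$. If
$\phi\in\Ham(T^*B)$ maps $\gr(\d U)$ onto $\gr(\d U')$, then
$\norm{\phi}\geq\osc(U-U')$.
\end{thm}

\begin{dfn}
An element $\phi\in\Ham(\R^{2N})$ {\em has gap $c$} if there are
$U,U'\in C^\infty_{\mathrm c}(\R^N)$ such that
$\phi(\gr(\d U))=\gr(\d U')$ and $\osc(U-U')\geq c$.
\end{dfn}

\begin{lem}\label{lem:gap}
Suppose $\phi_i\in\Ham(\R^{2N})$ has gap $c_i$, for $i=1,\dots,p$. Then
$\norm{\phi_i}\geq c_i$. For all large $\lambda$, the element
$\phi_1\times\cdots\times\phi_p$ of
$\Ham\bigl((\R^{2N}/\lambda\Z^{2N})^p\bigr)$ has norm at least $\sum c_i$.
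\end{lem}

\begin{proof}
A compactly supported isotopy of $T^*\R^N$ can be viewed in the cotangent
bundle of a large torus. So the first assertion follows from Theorem
\ref{thm:graphs}.

Let $U_i,U_i'$ be the functions for $\phi_i$. Take $\lambda$ so large that
$(-\lambda/2,\lambda/2)^{2N}$ contains the supports of isotopies leading to
the $\phi_i$, and the closures of the parts of the graphs off the zero
section. Let $B:=(\R^N/\lambda\Z^N)^p$, $U:=\sum U_i(q_i)$ and
$U':=\sum U_i'(q_i)$. Lift any Hamiltonian isotopy from $1$ to
$\phi_1\times\cdots\times\phi_p$ to the covering space $T^*B$. Its endpoint
maps $\gr(\d U)$ to the translate of $\gr(\d U')$ by a constant covector.
This covector is zero, because Hamiltonian isotopies preserve exactness.
Normalize the Hamiltonian to have mean zero on the torus, and cut off its lift
outside the track of $\gr(\d U)$. This does not increase the oscillation. By
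Theorem \ref{thm:graphs} the length of the isotopy is at least
$\osc(U-U')\geq\sum c_i$.
\end{proof}

\section{Normed Groups and Involutions}\label{sec:invol}

\subsection{An Inequality of Milnor--Wood Type}
Fix $k\geq5$. Let $D_k$ be the free product of $k$ groups of order two, with
generators $t_1,\dots,t_k$, and let $\rho:=t_1\cdots t_k$. The next argument
follows the method of \cite{Wo}.

\begin{lem}\label{lem:MW}
Suppose that a product, in some order, of conjugates of
$\rho^{d_1},\dots,\rho^{d_b}$ and of $n$ conjugates of generators is trivial
in $D_k$. Then $(k-4)\cdot|\sum d_j|\leq n$.
\end{lem}

\begin{proof}
Identify the boundary of the hyperbolic plane with $\R/\Z$. A half-turn $h$
has a lift $\tilde h:\R\to\R$ with $x<\tilde h(x)<x+1$, and then
$\tilde h^2(x)=x+1$. Let $p_i:=i/(k-2)$. For $1\leq i\leq k-2$ let $h_i$ be a
half-turn about a point of the geodesic from $p_{i-1}$ to $p_i$. Then
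$\tilde h_{k-2}\cdots\tilde h_1(0)=1$. Sliding the center of $h_1$ along its
geodesic changes the derivative of $h_{k-2}\cdots h_1$ at the fixed point
$p_0$, so we may assume that this isometry is hyperbolic. Its inverse is then
a product $h_kh_{k-1}$ of two half-turns. Now $\tilde h_k\cdots\tilde h_1$ is
an integer translation whose value at $0$ lies in $(1,3)$, so it is
$x\mapsto x+2$.

Consider the group of pairs $(f,c)$, where $f$ is an increasing homeomorphism
of $\R$ commuting with $x\mapsto x+1$ and $c\in\R$, modulo the central element
$(x\mapsto x+1,\,1)$. The rule $t_i\mapsto(\tilde h_{k+1-i},\frac12)$ defines
a homomorphism from $D_k$ to this group. The {\em displacement}
$\sup_x|f(x)-x-c|$ is well defined and subadditive. Conjugates of the $t_i$
have displacement at most $\frac12$. The image of $\rho$ is central, and
$\rho^d$ has displacement $|d|(\frac k2-2)$. The assertion follows.
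\end{proof}

\subsection{Adjoining Involutions}

\begin{prop}\label{prop:invol}
Let $\Gamma$ be a normed group, $s\in\Gamma$ and $k\geq5$. There is a norm
preserving homomorphism $\iota:\Gamma\to\Gamma'$ to a normed group, such that
$\iota(s)=t_1\cdots t_k$ with $t_i^2=1$ and $|t_i|\leq|s|/(k-4)$.
\end{prop}

\begin{proof}
Let $\Gamma'$ be the quotient of $\Gamma*D_k$ by the relation $s=\rho$. Give
weight $|g|$ to $g\in\Gamma$, and weight $|s|/(k-4)$ to each $t_i$. Define the
norm of an element of $\Gamma'$ as the infimum of the total weights of its
expressions as a product of conjugates of such elements. We must show that if
$\iota(g)$ has an expression of total weight $c$, then $|g|\leq c$.

Take complexes $Y_-$ and $Y_+$ with fundamental groups $\Gamma$ and $D_k$.
Join them by a cylinder $S^1\times[-1,1]$, attached along $s$ and $\rho$. The
resulting space $Y$ has fundamental group $\Gamma'$. The given expression
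yields a map to $Y$ from a disc with holes. The outer boundary goes to a loop
in $Y_-$ representing $g$. The boundary of each hole goes to a loop in $Y_-$
or in $Y_+$ representing the corresponding weighted element. Make the map
transverse to $S^1\times\{0\}$, and cut along the preimage of this circle.

Let $\Sigma$ be a piece on the side of $Y_+$. It is a connected planar
surface, bounded by $n$ holes labeled by involutions, and by cut circles that
map to $S^1$ with degrees $d_1,\dots,d_b$. Put $d:=\sum d_j$. Lemma
\ref{lem:MW} gives
\[ |s^d|\leq|d|\cdot|s|\leq n\cdot|s|/(k-4). \]
Fill in the $n$ holes and make one new hole. The given map on the cut circles
extends to a map from this new surface to $S^1\times\{0\}$, of degree $-d$ on
the new boundary circle, since the total degree is then zero.

After doing this for every such piece, we have a disc with holes mapping to a
space that deformation retracts to $Y_-$. It expresses $g$ as a product of
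conjugates of elements of $\Gamma$, whose norms add up to at most $c$.
\end{proof}

\section{The Cascade}\label{sec:cascade}

\subsection{Statement}
Let $Q$ be the unit sphere of a euclidean space, and let $(V_s)_{s\in S}$ be a
finite family of vector fields on $Q$. We denote by $F(S)$ the free group on
$S$. For a word $w=s_1^{e_1}\cdots s_n^{e_n}$, where $e_i=\pm1$, put
\[ f_w:=\exp(e_1V_{s_1})\cdots\exp(e_nV_{s_n}). \]

\begin{dfn}\label{dfn:contr}
The word $w$ is {\em $C$-contractible} if there are vector fields
$V_1^\theta,\dots,V_n^\theta$, continuous and piecewise smooth in
$\theta\in[0,1]$, such that:
\begin{enumerate}
\item[(a)] $V_i^0=e_iV_{s_i}$ and $V_i^1=0$.
\item[(b)] $\exp(V_1^\theta)\cdots\exp(V_n^\theta)=\mathrm{id}$ for every
$\theta$.
\item[(c)] $|V_i^\theta|$, $|\nabla V_i^\theta|$ and
$|\partial_\theta V_i^\theta|$ are at most $C$ everywhere.
\end{enumerate}
\end{dfn}

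Here $|\nabla V|$ is the operator norm. The essential feature of the next
theorem is that $R$ does not depend on the dimension of $Q$.

\begin{thm}[Cascade]\label{thm:cascade}
Given $\ell\geq1$, $C\geq1$ and $\epsilon>0$, there is an integer $R$ with the
following property. Let $Q$ and $V_s$ be as above, with
$|V_s|,|\nabla V_s|\leq C$. Let $u\in C^\infty(Q)$ and $a_s\geq0$ satisfy
\begin{equation}\label{eqn:hyp}
|\d(u\circ f_w)|\leq C,\qquad |V_s(u\circ f_w)|\leq a_s
\end{equation}
for all $s\in S$ and all words $w$ of length at most $R$. Then for all large
$N$ there is a homomorphism $\phi:F(S)\to\Ham(\R^{2N})$ such that:
\begin{enumerate}
\item[(i)] $\norm{\phi(s)}\leq2a_s+\epsilon$ for $s\in S$.
\item[(ii)] $\norm{\phi(w)}\leq\epsilon$ for every $C$-contractible word $w$
of length at most $\ell$.
\item[(iii)] $\phi(w)$ has gap $\osc(u-u\circ f_w)$ for every word $w$ of
length at most $\ell$.
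\end{enumerate}
\end{thm}

The proof is completed in Subsection \ref{subsec:end}. Put
$C_1:=2Ce^{C\ell}$, choose an integer $m$ with $8\ell CC_1/m\leq\epsilon$, and
let $R:=m(2\ell+2)$.

\subsection{The Construction}
Let $\hat f$ denote the cotangent lift of a diffeomorphism $f$ of $Q$. It maps
$\gr(\d v)$ to $\gr(\d(v\circ f^{-1}))$. The lift of the flow of $V$ is
generated by the fiberwise linear Hamiltonian $H_V(\xi):=\xi(V)$. If
$|\nabla V|\leq C$, then in time $t$ it multiplies lengths of covectors by at
most $e^{C|t|}$.

Consider the compact set
$Z_0:=\{c\cdot\d u_q : q\in Q,\ 0\leq c\leq1/m\}\subset T^*Q$.
By (\ref{eqn:hyp}), for words $w$ of length at most $R$ the sets
$\hat f_w(Z_0)$ lie in the open set defined by
\begin{equation}\label{eqn:good}
|\xi|<2C/m,\qquad |H_{V_s}(\xi)|<(a_s+\epsilon/2)/m\quad(s\in S).
\end{equation}
So there are compact subsets $Z_1,\dots,Z_R$ of this open set such that
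\[ Z_i\cup\hat f_s^{\pm1}(Z_i)\subset\Int Z_{i+1}\qquad(0\leq i<R,\ s\in S). \]
Indeed, take small compact neighborhoods $N_1,\dots,N_R$ of $Z_0$, each in the
interior of the next, and let $Z_i$ be the union of the sets $\hat f_w(N_i)$
over words of length at most $i$.

Let $B:=\{|\xi|\leq2C_1/m\}$. The function $H_{V_s}$ is constant along its own
flow. Hence, multiplying it by a cutoff with values in $[0,1]$, we get a
function $G_s$ that is supported in $B$, equals $H_{V_s}$ near the track of
$Z_R$ under this flow for times in $[-1,1]$, and satisfies
\begin{equation}\label{eqn:Gs}
|G_s|\leq(a_s+\epsilon/2)/m .
\end{equation}

Take any $m'\geq m$. By polar coordinates, $Q^m\times\R^{m'}$ is diffeomorphic
to an open subset of $\R^N$, where $N:=m\dim Q+m'$. We work in the open subset
$(T^*Q)^m\times T^*\R^{m'}$ of $\R^{2N}$, and we write $\xi_j$ for the $j$-th
coordinate in $(T^*Q)^m$. Fix $b\in C_{\mathrm c}^\infty(\R^{m'})$ with values
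in $[0,1]$ and $b(0)=1$.

Define compact sets
$E_j\subset E_j^+\subset(T^*Q)^{m-j}\times T^*\R^{m'}$ by descending
induction. Let
\[ E_m:=\{c\cdot\d b_z : z\in\supp b,\ |c|\leq\max|u|\}. \]
Let $E_j^+$ be a compact neighborhood of $E_j$, and let $E_{j-1}$ be a compact
neighborhood of $B\times E_j^+$. With $n_j:=(m-j)(2\ell+2)$, define the {\em
inner} and {\em outer} sets
\[ I_j:=(Z_{n_j})^j\times E_j,\qquad
O_j:=(Z_{n_j+2\ell+1})^{j-1}\times B\times E_j^+ . \]
They are nested:
\begin{equation}\label{eqn:nest}
I_j\subset O_j\subset\Int I_{j-1}\qquad(1\leq j\leq m).
\end{equation}

Choose a smooth function $\chi_j$ of all the coordinates except $\xi_j$, with
values in $[0,1]$, that equals $1$ near $(Z_{n_j+\ell})^{j-1}\times E_j$ and
is supported in $(Z_{n_j+\ell+1})^{j-1}\times E_j^+$. Define homomorphisms
$\phi_j:F(S)\to\Ham(\R^{2N})$ by $\phi_0:=1$ and
\[ \phi_j(s):=\exp\bigl(\chi_j\cdot G_s(\xi_j)\bigr)\cdot\phi_{j-1}(s). \]
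We compare them with the uncut actions $\rho_j$. By definition $\rho_j(w)$
acts by $\hat f_w$ on each of $\xi_1,\dots,\xi_j$, and fixes the remaining
coordinates.

\begin{lem}\label{lem:inner}
For every word $w$ of length at most $\ell$ one has $\phi_j(w)=\rho_j(w)$ on
$I_j$.
\end{lem}

\begin{proof}
Use induction on $j$. The set $I':=(Z_{n_j+\ell})^j\times E_j$ lies in
$I_{j-1}$, so $\phi_{j-1}(s^{\pm1})=\rho_{j-1}(s^{\pm1})$ on it. At points of
$I'$ the map $\exp(\pm\chi_jG_s(\xi_j))$ acts by $\hat f_s^{\pm1}$ on $\xi_j$
and fixes the other coordinates. Start at a point of $I_j$ and apply the
factors of $\phi_j(w)$ one by one. Each coordinate is moved at most $\ell$
times, so we never leave $I'$.
\end{proof}

\subsection{The Relations}

\begin{lem}\label{lem:rel}
Let $w$ be a $C$-contractible word of length at most $\ell$. Then
$\kappa_j:=\phi_j(w)\phi_{j-1}(w)^{-1}$ is joined to $1$ by a path,
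parametrized by $[-1,1]$, whose Hamiltonian is supported in
$O_j\setminus\Int I_j$ and has absolute value at most $2\ell CC_1/m$.
\end{lem}

\begin{proof}
Step 1. Write $w=s_1^{e_1}\cdots s_n^{e_n}$. Then $\kappa_j$ is the product of
the conjugates of $\exp(e_i\chi_jG_{s_i}(\xi_j))$ by $\phi_{j-1}(w_i)$, for
certain initial subwords $w_i$ of $w$. The support of $\chi_jG_{s_i}(\xi_j)$
lies in $O_j\subset I_{j-1}$. So by Lemma \ref{lem:inner} we may conjugate by
$\rho_{j-1}(w_i)$ instead. Therefore
\[ \kappa_j=\prod_{i=1}^n\exp\bigl(\chi_{j,i}\cdot e_iG_{s_i}(\xi_j)\bigr),
\qquad\chi_{j,i}:=\chi_j\circ\rho_{j-1}(w_i)^{-1}. \]
Each $\chi_{j,i}$ equals $1$ near $(Z_{n_j})^{j-1}\times E_j$, and is
supported in $(Z_{n_j+2\ell+1})^{j-1}\times E_j^+$.

\medskip\noindent
Step 2. Choose $\chi:T^*Q\to[0,1]$, supported in $B$ and equal to $1$ where
$|\xi|\leq C_1/m$. For $\theta\in[0,1]$ let
$G_i^\theta:=\chi H_{V_i^\theta}$, with $V_i^\theta$ as in Definition
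\ref{dfn:contr}. For $\theta\in[-1,0]$ let $G_i^\theta$ interpolate linearly
from $e_iG_{s_i}$ to $G_i^0$. Then
$|\partial_\theta G_i^\theta|\leq2CC_1/m$. The path
\[ \kappa_j^\theta:=\prod_{i=1}^n
\exp\bigl(\chi_{j,i}\cdot G_i^\theta(\xi_j)\bigr) \]
leads from $\kappa_j$ to $1$. By the variation formula its Hamiltonian
$K^\theta$ is supported in $O_j$, and $|K^\theta|\leq2\ell CC_1/m$.

\medskip\noindent
Step 3. It remains to show that $K^\theta(x)=0$ for $x\in I_j$. Along the
broken trajectory starting at $x$ only $\xi_j$ moves, and all the cutoffs
equal $1$ nearby. For $\theta\leq0$ this follows from the choice of $G_s$ and
$\chi$. For $\theta\geq0$ it holds because $|\xi_j|$ stays below
$2Ce^{C\ell}/m=C_1/m$. Hence $\kappa_j^\theta(x)=x$ by Definition
\ref{dfn:contr}(b).

For $\theta\leq0$ the functions $\partial_\theta G_i^\theta$ vanish along the
trajectory, so $K^\theta(x)=0$. For $\theta\geq0$, the number $K^\theta(x)$ is
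a value of the Hamiltonian that the variation formula assigns to the uncut
family $\prod_i\exp(H_{V_i^\theta})$ on $T^*Q$. That family is constant, so
this Hamiltonian has zero differential. It is also fiberwise linear, and hence
it is zero.
\end{proof}

\subsection{End of the Proof}\label{subsec:end}

\begin{proof}[Proof of Theorem \textup{\ref{thm:cascade}}]
Take $\phi:=\phi_m$.

\medskip\noindent
(i) By (\ref{eqn:Gs}), $\phi(s)$ is a product of $m$ elements of norm at most
$(2a_s+\epsilon)/m$.

\medskip\noindent
(ii) We have $\phi(w)=\kappa_m\cdots\kappa_1$. By (\ref{eqn:nest}) the sets
$O_j\setminus\Int I_j$ are pairwise disjoint. So the product of the paths in
Lemma \ref{lem:rel} is generated by the sum of their Hamiltonians, and this
sum has oscillation at most $4\ell CC_1/m$. Thus
$\norm{\phi(w)}\leq8\ell CC_1/m\leq\epsilon$.

\medskip\noindent
(iii) Define compactly supported functions on $\R^N$ by
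\[ U:=\frac{b(z)}m\sum_{j=1}^mu(q_j),\qquad
U':=\frac{b(z)}m\sum_{j=1}^mu(f_w^{-1}(q_j)). \]
Over $P:=Q^m\times\supp b$, both $\gr(\d U)$ and the zero section lie in
$I_m$. By Lemma \ref{lem:inner}, $\phi(w)$ maps them onto the parts over $P$
of $\gr(\d U')$ and of the zero section respectively. All the Hamiltonians
defining $\phi$ vanish on the zero section, so $\phi(w)$ preserves the zero
section. Hence it also preserves the part of the zero section outside $P$,
where both graphs coincide with it. Thus $\phi(w)(\gr(\d U))=\gr(\d U')$.
Restricting to $z=0$ and $q_1=\cdots=q_m$ gives
$\osc(U-U')\geq\osc(u-u\circ f_w)$.
\end{proof}

\section{Universality of Hofer's Metric}\label{sec:univ}

\subsection{Flows for Involutions}
Let $\Delta$ be a finite set, and let $Q$ be the unit sphere of
$\CC^\Delta\oplus\CC^\Delta$, with points $(\psi,\psi')$. A function
$v:\Delta\to\R$ gives a function
\[ u_v(\psi,\psi'):=\sum_{x\in\Delta}v(x)\,|\psi_x|^2 \]
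on $Q$, and $|\d u_v|\leq2\max|v|$. Let $t$ be a permutation of $\Delta$ with
$t^2=1$, viewed as a unitary operator. The operator
$Y:=\frac{\pi\sqrt{-1}}2(1-t)$ is skew-hermitian, $\norm{Y}\leq\pi$, and
$e^Y=t$. The linear flow of $Y$ would lose a factor $\pi/2$ in our estimates.
A change of time removes this loss.

\begin{lem}\label{lem:flow}
For $0<\eta\leq1$ there is a constant $C(\eta)$, independent of $\Delta$ and
$t$, with the following property. There is a smooth family of vector fields
$V^\theta$ on $Q$, $\theta\in[0,1]$, such that:
\begin{enumerate}
\item[(a)] $V^1=Y\oplus0$, and $\exp(V^\theta)=t\oplus1$ for every $\theta$.
\item[(b)] $|V^\theta|,|\nabla V^\theta|,|\partial_\theta V^\theta|\leq
C(\eta)$.
\item[(c)] $|V^0u_v|\leq(1+2\eta)\max_x|v(tx)-v(x)|$ for every $v$.
\end{enumerate}
\end{lem}

\begin{proof}
For each two-element orbit $P=\{x,tx\}$ let
$m_P:=|\psi_x|^2+|\psi_{tx}|^2$, and let $J_P$ be the derivative of
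$|\psi_x|^2$ along $Y$. Along the flow $e^{rY}$ the number $m_P$ is constant,
and $|\psi_x|^2$ has the form $c_0+c_1\cos(\pi r+c_2)$, with values in
$[0,m_P]$. Therefore
\[ J_P\circ t=-J_P,\qquad|J_P|\leq\tfrac\pi2m_P,\qquad
\int_0^1|J_P\circ e^{rY}|\,\d r\leq m_P. \]
Define
\[ \mu:=\eta+\sum_P\sqrt{J_P^2+(\eta/|\Delta|)^2},\qquad
\mu_\theta:=(1-\theta)\mu+\theta,\qquad
\bar\mu_\theta:=\int_0^1\mu_\theta\circ e^{rY}\,\d r . \]
The function $\mu_\theta$ is $t$-invariant, so $\bar\mu_\theta$ is constant
on the orbits of $Y$. Let
$V^\theta:=(\bar\mu_\theta/\mu_\theta)\cdot(Y\oplus0)$. The time this field
takes to go from $\psi$ to $e^Y\psi$ along the orbit is
$\int_0^1\mu_\theta(e^{rY}\psi)\,\d r/\bar\mu_\theta=1$. This proves (a).

We have $\eta\leq\mu_\theta,\bar\mu_\theta\leq4$. The quadratic forms $J_P$
depend on disjoint sets of coordinates, and
$|\nabla J_P|^2\leq\pi^2m_P$. So $\mu_\theta$ and $\bar\mu_\theta$ have
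gradients of length at most $\pi$. This proves (b).

Finally $Yu_v=\sum_P(v(x)-v(tx))J_P$. Since $\sum|J_P|\leq\mu$ and
$\bar\mu_0\leq1+2\eta$, we obtain (c).
\end{proof}

\subsection{Norms on Free Groups}

\begin{thm}\label{thm:free}
Let $F$ be a free group of finite rank with any norm, let $T\subset F$ be
finite, and let $\epsilon>0$. For all large $N$ there is a homomorphism
$\phi:F\to\Ham(\R^{2N})$ such that, for every $g\in T$, one has
$\norm{\phi(g)}\leq|g|+\epsilon$, and $\phi(g)$ has gap $|g|-\epsilon$.
\end{thm}

\begin{proof}
Step 1. We may assume that $T$ contains a basis of $F$. Let $E\geq1$ bound the
norms of the elements of $T$. We use parameters $k\geq5$ and $\eta\in(0,1]$,
to be fixed at the end.

Let $A:=T\times\{1,\dots,k\}$. Repeated use of Proposition \ref{prop:invol}
gives a norm preserving homomorphism $\iota:F\to\Lambda$, and elements
$t_a\in\Lambda$, $a\in A$, with
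\[ t_a^2=1,\qquad\iota(g)=t_{(g,1)}\cdots t_{(g,k)},\qquad
|t_{(g,i)}|\leq|g|/(k-4)\qquad(g\in T). \]
We may assume that the $t_a$ generate $\Lambda$. Let $\len$ be the ordinary
word length on $\Lambda$ for these generators.

Let $w_g$ be the word $(g,1)\cdots(g,k)$. Define a homomorphism
$\jmath:F\to F(A)$ by sending each basis element $g$ to $w_g$. For $g\in T$
the word $r_g:=\jmath(g)w_g^{-1}$ is trivial in $\Lambda$. Choose $\ell$ so
that all the words $r_g$ have length at most $\ell/2-1$. Put
$C:=\max(E,3C(\eta),100)$, and let $R$ be the integer that Theorem
\ref{thm:cascade} assigns to $(\ell,C,\eta)$.

\medskip\noindent
Step 2. We now choose the sphere. Let $R':=\ell(R+1)$, and take an integer $D$
with $E(2R'+1)/D\leq\eta$. For $x\in\Lambda$ put
\[ v(x):=\tfrac12\min(|x|,E)\cdot\max\bigl(0,1-\len(x)/D\bigr). \]
Since $ht_ax=(ht_ah^{-1})\cdot hx$, we have
\begin{equation}\label{eqn:lip}
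|v(ht_ax)-v(hx)|\leq\tfrac12|t_a|+\eta\qquad\text{whenever }\len(h)\leq R'.
\end{equation}
Let $\Delta:=\{x:\len(x)\leq D+R'\}$. For $x\in\Delta$ let $\tilde a(x):=t_ax$
if this lies in $\Delta$, and $\tilde a(x):=x$ otherwise. Then $\tilde a^2=1$.

A word $w$ in $A$ now has a value $\bar w\in\Lambda$, and also defines a
permutation $\tilde w$ of $\Delta$. If $w$ has length at most $R'$, then
$\tilde w^{-1}(y)=\bar w^{-1}y$ for all $y$ in the support of $v$. Therefore
\begin{equation}\label{eqn:true}
v(\tilde w(x))=v(\bar wx)\qquad\text{for all }x\in\Delta.
\end{equation}

Let $Q$ be the unit sphere of $\CC^\Delta\oplus\CC^\Delta$, and let $u:=u_v$.
Let $S_0$ consist of $A$ and of new letters $z_g$, $g\in T$. Let $S$ consist
of the letters $s\in S_0$ and of copies $s'$ of them. For $a\in A$ let $Y_a$
and $V_a$ be the operator $Y$ and the field $V^0$ of Lemma \ref{lem:flow} for
$t=\tilde a$. Let $Y_{z_g}$ be the logarithm of the unitary operator
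$\tilde r_g$ with eigenvalues in $\sqrt{-1}\,(-\pi,\pi]$. Put
\[ V_{z_g}:=Y_{z_g}\oplus0,\qquad V_{s'}:=0\oplus Y_s\quad(s\in S_0). \]

\medskip\noindent
Step 3. We verify (\ref{eqn:hyp}). A word $w$ in $S$ of length at most $R$
acts on the first summand as a word in $A$ of length at most $\ell R$. By
(\ref{eqn:true}), $u\circ f_w=u_{v'}$, where $v'(x)=v(hx)$ for some $h$ with
$\len(h)\leq\ell R$. So $|\d(u\circ f_w)|\leq E$. By (\ref{eqn:lip}) and Lemma
\ref{lem:flow}(c) we can take
\[ a_s:=(1+2\eta)(\tfrac12|t_s|+\eta)\qquad\text{for }s\in A. \]
For all other letters we can take $a_s:=0$. This is clear for the primed
letters. As for $z_g$, equation (\ref{eqn:true}) shows that
$v'\circ\tilde r_g=v'$. So the diagonal operator $v'$ commutes with
$\tilde r_g$, and hence with $Y_{z_g}$.

\medskip\noindent
Step 4. Let $c_g:=r_gz_g^{-1}$, and let $c_g'$ be its primed copy. The word
$c_g(c_g')^{-1}$ has length at most $\ell$. We claim that it is
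$C$-contractible; the argument is the rotation trick of Whitehead's lemma.

First deform each $V_a$ to $Y_a\oplus0$, by Lemma \ref{lem:flow}. The list of
vector fields of our word now has the form
\[ Y_1\oplus0,\ \dots,\ Y_n\oplus0,\ \ -(0\oplus Y_n),\ \dots,\
-(0\oplus Y_1), \]
where $\norm{Y_i}\leq\pi$ and $e^{Y_1}\cdots e^{Y_n}=1$. Next conjugate the
second half of the list by the rotations of $\CC^\Delta\otimes\R^2$ through
angles from $0$ to $\pi/2$. This turns $0\oplus Y_i$ into $Y_i\oplus0$.
Finally multiply all the fields by a scalar decreasing from $1$ to $0$. At
every stage the product of the time-one maps is the identity. Giving each
stage a third of the interval, we get the bounds of Definition
\ref{dfn:contr}(c).

\medskip\noindent
Step 5. Let $\phi'$ be the homomorphism given by Theorem \ref{thm:cascade},
and let $\phi:=\phi'\circ\jmath$. In $F(S)$ we have
$\jmath(g)=c_g(c_g')^{-1}\cdot c_g'z_g\cdot w_g$. Hence
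\[ \norm{\phi(g)}\leq(1+\ell+k)\,\eta+
k(1+2\eta)\Bigl(\frac{|g|}{k-4}+2\eta\Bigr). \]
This is at most $|g|+\epsilon$ if we first take $k$ large, which fixes $\ell$,
and then take $\eta\leq\epsilon$ small.

Let $x:=\iota(g)$. At the basis vectors of the first summand indexed by $1$
and by $x^{-1}$, the function $u\circ f_{\jmath(g)}-u$ takes the values $v(x)$
and $-v(x^{-1})=-v(x)$. So $\phi(g)$ has gap
$2v(x)\geq|g|(1-\ell/D)\geq|g|-\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:B}}]
Let $F$ be the free group on symbols $[g]$, $g\in T\cup T\cdot T$, with the
norm pulled back from $\Gamma$. The elements $[g][h][gh]^{-1}$ have norm zero.
Apply Theorem \ref{thm:free} and Lemma \ref{lem:gap} to these elements and to
the basis. Send $g$ to the image of $[g]$, and send the remaining elements of
$\Gamma$ to $1$. This proves the first assertion.

The metric ultraproduct is the group of sequences of bounded norm, modulo
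those whose norms tend to $0$ along the ultrafilter. Exhausting a countable
dense subgroup of $\Gamma$ by finite sets, and letting $\epsilon$ tend to $0$
slowly with $N$, we embed this subgroup isometrically. The ultraproduct is
complete, so the embedding extends to $\Gamma$.
\end{proof}

\section{Area and Coordinate Projections}\label{sec:area}

In this section $X$ is a closed connected Riemannian manifold, and
$0<\eta<\frac12$.

\subsection{An Embedding}
For a bivector $\xi$ in $\R^d$ put $\nu(\xi):=\sum_{i<j}|\xi_{ij}|$. A
Lipschitz disc $\tau$ in $\R^d$ has the {\em $\nu$-area}
$\nu(\tau):=\int\nu(\partial_1\tau\wedge\partial_2\tau)$. This is at least its
euclidean area, with equality for coordinate squares.

\begin{lem}\label{lem:embed}
There is a smooth embedding $X\subset\R^d$, for some $d$, such that
$(1-\eta)|\xi|\leq\nu(\xi)\leq|\xi|$ for every simple bivector $\xi$ tangent
to $X$. Here $|\xi|$ is the Riemannian norm.
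\end{lem}

\begin{proof}
By Nash's theorem we may assume that $X\subset\R^{d_0}$ isometrically, with
$d_0\geq2$. Let $l_1,l_2,\dots$ be independent standard Gaussian linear forms
on $\R^{d_0}$. By the law of large numbers for U-statistics, the seminorms
$\binom d2^{-1}\sum_{i<j\leq d}|(l_i\wedge l_j)(\xi)|$ on
$\bigwedge^2\R^{d_0}$ converge almost surely to their expectation, on a
countable dense set and hence uniformly on compact sets. By rotation
invariance the limit is a positive constant on unit simple bivectors. So a
suitable multiple of $(l_1,\dots,l_d)$ works when $d$ is large.
\end{proof}

\subsection{Discs Near the Manifold}
Fix such an embedding. The next proposition is proved by the direct method for
the Plateau problem; cf.\ \cite{St}.

\begin{prop}\label{prop:lsc}
Let $\sigma$ be a smooth loop in $X$, and let $a$ be a real number with
$a<(1-\eta)\Fill(\sigma)$. There is a neighborhood of $X$ in $\R^d$ in which
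every Lipschitz disc with boundary $\sigma$ has $\nu$-area greater than $a$.
\end{prop}

\begin{proof}
Otherwise there are discs $\tau_n$ with boundary $\sigma$ and
$\nu(\tau_n)\leq a$, whose distance from $X$ tends uniformly to $0$.

\medskip\noindent
Step 1. After reparametrizing and mollifying we may assume that $\tau_n$ is
smooth, $\limsup\nu(\tau_n)\leq a$, and $\tau_n(z)=\sigma(z/|z|)$ for
$|z|\geq\frac12$. Let $e$ be a smooth complex function on the disc, with
$e(z)=0$ for $|z|\leq\frac12$ and $e(z)=z$ for $|z|=1$. The maps
$(\tau_n,e)$ have bounded euclidean area. Add $1/n$ times the flat metric to
the pullback of the euclidean metric by $(\tau_n,e)$, and uniformize the
result. We get orientation preserving diffeomorphisms $h_n$ of the closed
disc, fixing three given boundary points, such that the maps
$(\tau_n,e)\circ h_n$ have bounded Dirichlet energy.

By the Courant--Lebesgue lemma, applied to $e\circ h_n$, the boundary values
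of the $h_n$ are equicontinuous. Along a subsequence they converge uniformly
to a continuous map $h$ of the circle, of degree one and of class $H^{1/2}$,
and $\tau_n\circ h_n$ converges weakly in $W^{1,2}$ to a map $\tau$. This map
takes values in $X$ and has trace $\sigma\circ h$. The $2\times2$ minors of
the derivatives converge as distributions, so their $L^1$ norms are lower
semicontinuous. Thus $\nu(\tau)\leq a$.

\medskip\noindent
Step 2. In the angular coordinate write $h(\theta)=\theta+y(\theta)$, where
$y$ is a real function of class $H^{1/2}$. Extend $y$ to a $W^{1,2}$ function
on the annulus $1\leq|z|\leq3$ that vanishes for $|z|\geq2$. Extend $\tau$ to
this annulus by $\sigma(\theta+y)$. This adds no area, and the extended map is
smooth near its boundary loop $\sigma$.

Mollify $\tau$ away from the boundary, interpolating in the region where it is
smooth. The mollified maps converge strongly in $W^{1,2}$. Since the domain
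has dimension two, the Poincar\'e inequality shows that their distance from
$X$ tends uniformly to $0$, as in \cite[Section 4]{SU}. Projecting to $X$ we
obtain smooth discs with boundary $\sigma$, converging to $\tau$ in $W^{1,2}$.
By Lemma \ref{lem:embed} we get $(1-\eta)\Fill(\sigma)\leq a$, a
contradiction.
\end{proof}

\section{The Converse Stokes Theorem}\label{sec:converse}

\subsection{Connections on Cubical Complexes}
Let $K\subset\R^d$ be a connected finite union of closed $d$-dimensional cubes
of the grid $\delta\Z^d$, and let $K^1$ be its $1$-skeleton. The group
$F:=\pi_1(K^1)$ is free. A loop in $K^1$, such as the boundary $\partial\Box$
of a square of $K$, determines a conjugacy class in $F$.

Let $\g$ be the Lie algebra of $\Ham(\R^{2N})$. As in \cite{Ye}, a {\em
piecewise smooth} form on $K$ is a collection of smooth forms on the cubes,
compatible with pullback to faces.

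\begin{lem}\label{lem:cubical}
Let $\phi:F\to\Ham(\R^{2N})$ be a homomorphism such that
$\norm{\phi(\partial\Box)}<(1+\eta)\delta^2$ for every square. Then there is a
piecewise smooth $\g$-valued $1$-form $\alpha^0$ on $K$ such that:
\begin{enumerate}
\item[(i)] The holonomy along a loop in $K^1$ of class $g$ is conjugate to
$\phi(g)$.
\item[(ii)] $\int_\Box\norm{\curv(\alpha^0)}<(1+\eta)\delta^2$ for every
square.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\alpha^0:=0$ on a spanning tree. Each remaining edge defines a basis
element $g$ of $F$. On this edge put $\alpha^0:=c^{-1}\d c$, where $c$ is a
path from $1$ to $\phi(g)$ that is constant near its ends. This gives (i).

Consider a square. The form on its boundary vanishes near the corners, so it
extends to a flat connection on a collar. Rounding the corners, we may replace
the square by a disc with polar coordinates $(r,\theta)$. The boundary form is
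$c^{-1}\d c$ for a path $c(\theta)$ from $1$ to an element of norm less than
$(1+\eta)\delta^2$. By Lemma \ref{lem:shorten} there is a homotopy
$c(r,\theta)$, $\frac12\leq r\leq1$, with fixed endpoints, from a path $p$ of
length less than $(1+\eta)\delta^2$ to $c$. We take it to be stationary near
the ends of both parameter intervals. On the annulus use the flat connection
$c^{-1}\d c$. For $r\leq\frac12$ use $f(r)\,p^{-1}\d p$, where $f$ increases
from $0$ near $r=0$ to $1$ near $r=\frac12$. The curvature is
$\d f\wedge p^{-1}\d p$, and the integral of its norm is the length of $p$.
This gives (ii).

Finally extend over the higher cubes, by induction on dimension, with no
bounds. The coefficient of $\d x_i$ is prescribed compatibly on the facets
parallel to the $i$-th axis. It is extended by the operator
$1-\prod_{j\neq i}(1-P_j)$, where $P_j$ is linear interpolation between the
two facets orthogonal to the $j$-th axis.
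\end{proof}

The lack of bounds on the higher cubes is harmless, because we can squeeze
them into a set that contributes little to the mean curvature norm. For
$0<\omega<1$ choose a smooth nondecreasing function $k_\omega:\R\to\R$ with
$k_\omega(x+\delta)=k_\omega(x)+\delta$. We require it to equal the nearest
multiple of $\delta$ outside the intervals of length $\omega\delta$ centered
at the points of $(\Z+\frac12)\delta$. We call these the {\em short
intervals}. Let $k_\omega$ act on $\R^d$ coordinatewise. It preserves every
cube, and near a face it factors through that face. So
$\alpha^\omega:=k_\omega^*(\alpha^0)$ is smooth on $\Int K$.

\begin{lem}\label{lem:mean}
If $\omega$ is small enough, then the mean of
$\norm{\curv(\alpha^\omega)_{ij}}$ over each $d$-dimensional cube of $K$ is
less than $1+\eta$, for all $i<j$.
\end{lem}

\begin{proof}
We have
\[ \curv(\alpha^\omega)_{ij}(x)=k_\omega'(x_i)\,k_\omega'(x_j)\,
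\curv(\alpha^0)_{ij}(k_\omega(x)). \]
Integrate the norm first in $x_i$ and $x_j$, by substitution. The result is
bounded independently of $\omega$. If none of the other coordinates lies in a
short interval, it equals $\int_\Box\norm{\curv(\alpha^0)}$ for a square of
the cube. The remaining values of the other coordinates have relative measure
at most $d\omega$. Now use the strict inequality in Lemma
\ref{lem:cubical}(ii).
\end{proof}

\subsection{Averaging}

\begin{prop}\label{prop:finite}
Let $X$ be a closed connected Riemannian manifold, $\mathcal L$ a finite set
of smooth loops in $X$, and $E,\epsilon>0$. There is a Hamiltonian connection
$\alpha$ with $\norm{\curv(\alpha)}_\infty\leq1$, such that
$\norm{\MI(\alpha\mid\sigma)}\geq\min(\Fill(\sigma),E)-\epsilon$ for every
$\sigma\in\mathcal L$.
\end{prop}

\begin{proof}
Step 1. Take a small $\eta>0$, and embed $X\subset\R^d$ by Lemma
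\ref{lem:embed}. Put
\[ a(\sigma):=(1-\eta)\min(\Fill(\sigma),E)-\eta . \]
Let $c_0>0$ bound the sum of the $\ell^1$-lengths of the loops in
$\mathcal L$. For a large integer $n$ let $\delta:=n^{-2}$ and
$\Pi:=[0,n\delta]^d$. Let $K$ be the union of the closed cubes that meet
$X+\Pi$. Then $X+\Pi\subset\Int K$, and $K$ lies within distance
$2\sqrt d/n$ of $X$.

For $g\in F=\pi_1(K^1)$ let $n(g)\in[0,\infty]$ be the least number of
conjugates of boundaries of squares, with either orientation, whose product is
$g$. Then $|g|:=\min(\delta^2n(g),E)$ is a norm on $F$.

For $y\in\Pi$ and $\sigma\in\mathcal L$ consider the loop
$\sigma_y:=k_\omega\circ(\sigma+y)$. Call $y$ {\em good} if all the loops
$\sigma_y$ lie in $K^1$ and have length at most $c_0/\eta$. We claim that for
large $n$, for any $\omega$ and any good $y$, the class $g$ of $\sigma_y$
satisfies
\begin{equation}\label{eqn:lower}
|g|\geq a(\sigma)-\eta .
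\end{equation}
If not, then $|g|<E$, so $\sigma_y$ bounds a Lipschitz disc in $K$ of
$\nu$-area $|g|$. The straight homotopy from $\sigma$ to $\sigma_y$ has tracks
of length $O(1/n)$ and $\nu$-area $O(1/n)$, with constants depending only on
$d$, $c_0$ and $\eta$. For large $n$ the union of the disc and this annulus
contradicts Proposition \ref{prop:lsc}. Fix such an $n$, requiring also that
$(1+1/n)^d\leq1+\eta$.

\medskip\noindent
Step 2. Let $T\subset F$ be a finite set representing the boundaries of all
squares, and all classes of loops in $K^1$ of length at most $c_0/\eta$. By
Theorem \ref{thm:free} there is a homomorphism $\phi$ that satisfies the
hypothesis of Lemma \ref{lem:cubical}, and such that $\phi(g)$ has gap
$|g|-\eta$ for $g\in T$. Let $\alpha^0$ be the resulting form.

We now choose $\omega$. The function $k_\omega'$ has mean $1$ over a period.
So the mean over $y\in\Pi$ of the $\ell^1$-length of $\sigma_y$ is the
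$\ell^1$-length of $\sigma$. By Markov's inequality, the length condition on
$y$ fails on a set of relative measure at most $\eta$. Next, $\sigma_y$ lies
in $K^1$ unless at some time two coordinates of $\sigma+y$ lie in closed short
intervals. As $\omega\to0$, the set of such $y$ decreases to the set where at
some time two coordinates lie in $(\Z+\frac12)\delta$. This is a null set,
because a smooth plane curve has measure zero. So we can fix $\omega$ such
that the good set $\Pi'$ has relative measure at least $1-2\eta$, and such
that Lemma \ref{lem:mean} applies.

\medskip\noindent
Step 3. Let $\alpha_y$ be the pullback of $\alpha^\omega$ to $X$ by
$x\mapsto x+y$. For $y\in\Pi'$ and $\sigma\in\mathcal L$, Lemma
\ref{lem:cubical}(i) and (\ref{eqn:lower}) show that
$\MI(\alpha_y\mid\sigma)$ is conjugate to an element with gap
$a(\sigma)-2\eta$.

Let $\xi$ be a unit simple bivector at $x\in X$, so that $\nu(\xi)\leq1$. The
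set $x+\Pi$ is covered by at most $(n+1)^d$ cubes of $K$. By Lemma
\ref{lem:mean}, the mean of $\norm{\curv(\alpha_y)(\xi)}$ over $y\in\Pi'$ is
at most $(1+\eta)^2/(1-2\eta)$. This norm is a continuous function of
$(y,\xi)$ on a compact set. Approximating the normalized measure on $\Pi'$ by
averages of point masses, we find $y_1,\dots,y_p\in\Pi'$ such that
\[ \frac1p\sum_{i=1}^p\norm{\curv(\alpha_{y_i})(\xi)}\leq
\kappa:=\frac{(1+\eta)^2}{1-2\eta}+\eta \]
for all $\xi$.

Rescale each $\alpha_{y_i}$ by $1/(p\kappa)$. Let it act on the $i$-th factor
of $(\R^{2N}/\lambda\Z^{2N})^p$, where $\lambda$ is large enough for all the
supports involved and for Lemma \ref{lem:gap}. Let $\alpha$ be the sum of
these $p$ connections. Functions on different factors Poisson commute. So the
curvature of $\alpha$ is the sum of the curvatures, and its holonomy is the
product of the holonomies. Hence $\norm{\curv(\alpha)}_\infty\leq1$, and Lemma
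\ref{lem:gap} gives
\[ \norm{\MI(\alpha\mid\sigma)}\geq(a(\sigma)-2\eta)/\kappa . \]
As $\eta\to0$ the right side tends to $\min(\Fill(\sigma),E)$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:A}}]
Discs lift to coverings, so a loop and its projection have the same filling
area. Connections can be pulled back. So we may assume that $X$ is closed. The
upper bound is Lemma \ref{lem:stokes}.

A loop of length at most $L$ can be reparametrized on $[0,1]$ with speed at
most $L+1$. By the Arzel\`a--Ascoli theorem, for any $\eta>0$ there is a
finite set $\mathcal L$ of smooth loops, of length at most $L+2$, that is
uniformly $\eta$-dense among these. When $\eta$ is small, two such
$\eta$-close loops are joined by a geodesic homotopy of area at most
$\epsilon/3$. Their filling areas are then both infinite, or differ by at most
$\epsilon/3$. If $\norm{\curv(\alpha)}_\infty\leq1$, the norms of their
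holonomies also differ by at most $\epsilon/3$; this is Lemma \ref{lem:stokes}
for the annulus cut along an arc. Now apply Proposition \ref{prop:finite} to
$\mathcal L$, $E$ and $\epsilon/3$.
\end{proof}

Corollary \ref{cor:A} follows by letting $E\to\infty$ and $\epsilon\to0$.

\section{Unitary Connections}\label{sec:unitary}

\subsection{Random Words}
Consider words, not necessarily reduced, in the six letters
$x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$. Let $c(w)$ be the least number of
conjugates of letters whose product is $w$ in the free group. By
\cite[Propositions 2.1 and 2.5]{BGKM}, this is also the least number of
letters whose deletion makes $w$ trivial.

\begin{lem}\label{lem:word}
For every $k\geq1$ there is a word $w$, of length $n$ divisible by $k$, such
that $c(w)>n/100$, and no word of length $k$ occurs more than
$2\cdot6^{-k}n/k$ times among the $n/k$ consecutive blocks of $w$.
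\end{lem}

\begin{proof}
A trivial word of length $j$ is determined by a bracketing and by the letters
at the opening brackets. So there are at most $2^j6^{j/2}\leq5^j$ of them. The
number of words of length $n$ with $c(w)\leq n/100$ is therefore at most
\[ \sum_{j\leq n/100}\binom nj6^j5^{n-j}\leq
e^{0.06n}(6/5)^{n/100}5^n=o(6^n). \]
By the law of large numbers, the condition on blocks holds for a proportion of
the words that tends to $1$ as $n\to\infty$.
\end{proof}

The next estimate is known; see \cite{GK, NP}.

\begin{lem}\label{lem:cocycle}
Let the free group act unitarily on a Hilbert space, and let $b$ satisfy
$b(vw)=b(v)+v\,b(w)$, with $|b|\leq1$ on letters. Then the mean of $|b(v)|^2$
over all words $v$ of length $k$ is at most $k$.
\end{lem}

\begin{proof}
Let $P$ be the mean of the six operators $s$, and $\mu$ the mean of the six
vectors $b(s)$. Expand the square of the norm of
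$b(s_1\cdots s_k)=\sum_js_1\cdots s_{j-1}b(s_j)$. The diagonal terms add up to
at most $k$. Since $s^{-1}b(s)=-b(s^{-1})$, the cross term for $i<j$ has mean
$-2\langle\mu,P^{j-i-1}\mu\rangle$. The operator $P$ is a self-adjoint
contraction, so $1+P+\cdots+P^{j-2}\geq0$. Hence the means of the cross terms
have a nonpositive sum.
\end{proof}

\subsection{The Loop}

\begin{proof}[Proof of Theorem \textup{\ref{thm:C}}]
Take three disjoint unit squares in the plane, joined to a base point outside
them by polygonal arcs that are disjoint except at that point. Let $\sigma_a$
run along the $a$-th arc, around the $a$-th square, and back. Let $w$ be as in
Lemma \ref{lem:word}, and let $\sigma:=w(\sigma_1,\sigma_2,\sigma_3)$.

Given a disc $\tau$ spanning $\sigma$, Sard's theorem and the area formula
provide a regular value in the interior of each square, such that the total
number of preimages of these three points is at most the area of $\tau$. The
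$\sigma_a$ freely generate the fundamental group of the complement of these
points. Hence $\Fill(\sigma)\geq c(w)>n/100$.

Write $\norm{-}_{\mathrm m}$ for the given matrix norm. For a unitary matrix
$g$ one has
$\norm{g-1}_{\mathrm m}\leq\norm{g}\leq\frac\pi2\norm{g-1}_{\mathrm m}$. Put
$g_a:=\MI(\alpha\mid\sigma_a)$. By Lemma \ref{lem:stokes},
$\norm{g_a-1}_{\mathrm m}\leq\norm{\curv(\alpha)}_\infty$. Fox's formula says
that
\[ \MI(\alpha\mid\sigma)-1=\sum_{a=1}^3\partial_a(w)\,(g_a-1), \]
where $\partial_a(w)$ is the Fox derivative, evaluated at $(g_1,g_2,g_3)$. For
a unit vector $\psi$, the function $b(v):=\partial_a(v)\psi$ satisfies the
hypotheses of Lemma \ref{lem:cocycle}. Summing $|b|$ over the blocks of $w$,
we get
\[ |b(w)|\leq2(n/k)\sqrt k=2n/\sqrt k. \]
This bounds the operator norm of $\partial_a(w)$. A unitarily invariant norm
satisfies $\norm{AB}_{\mathrm m}\leq\norm{A}_{\mathrm{op}}\norm{B}_{\mathrm m}$.
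Therefore
\[ \norm{\MI(\alpha\mid\sigma)}\leq
\frac{3\pi n}{\sqrt k}\,\norm{\curv(\alpha)}_\infty\leq
\frac{300\pi}{\sqrt k}\,\norm{\curv(\alpha)}_\infty\cdot\Fill(\sigma). \]
It remains to take $k$ large.
\end{proof}

\subsection{A Question on the Dimension}
In the cascade the error is of order $1/m$, where $m$ is the number of
factors. So our proofs give no bound on $N$ that is independent of $\epsilon$.

\begin{que}
Do Corollary \ref{cor:A} and Theorem \ref{thm:B} remain true for some fixed
value of $N$?
\end{que}

\end{document}
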